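\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\del{\partial}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\Pin{\mathrm{Pin}}
\newcommand\Sq{\mathrm{Sq}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\wKO{\widetilde{KO}}
\newcommand\Inv{\mathcal{R}^{\mathrm{inv}}}
\newcommand\Pos{\mathcal{R}^+_c}
\DeclareMathOperator{\inddiff}{ind-diff}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The depth of the $\alpha$-invariant in the Gromoll filtration\\
and harmonic spinors in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
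\maketitle

\begin{abstract}
Let $n\ge 9$ and $n\equiv 1,2\pmod 8$. We prove that the $\alpha$-invariant
\[\pi_{n-d-1}\Diff(D^d,\del)\to\Theta_n\to KO_n=\Z/2\]
is onto if and only if $d\ge5$. Surjectivity was known for $d\ge 6$, by work of
Crowley, Schick and Steimle.

For $d=5$ we multiply two copies of the Kirby--Siebenmann class in the group
$TOP_5$. This produces an element of order two in $\pi_1\Diff(D^5,\del)$, on
which we form Toda brackets. For $d=4$ we use the $\Pin(2)$-equivariant monopole
map to show that the quaternionic index of the Dirac operator vanishes for every
smooth spin family of $4$-spheres.

It follows that (a) every closed spin $5$-manifold has a metric with harmonic
spinors; (b) on such a manifold, the spaces of metrics of positive Ricci and of
positive sectional curvature have infinitely many non-trivial homotopy groups
unless they are empty; (c) the $\alpha$-invariant is non-zero on $\pi_n(PL_d)$
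exactly when $d\ge5$.
\end{abstract}

\section{Introduction}\label{sec:intro}

We determine how deep in the Gromoll filtration \cite{G} a homotopy sphere with
non-trivial $\alpha$-invariant can lie, and apply the answer to diffeomorphism
groups and spaces of metrics of closed spin $5$-manifolds.

For $n\ge7$, clutching identifies $\Gamma^n=\pi_0\Diff(D^{n-1},\del)$ with the
group $\Theta_n$ of homotopy $n$-spheres. Turning one parameter of a family of
diffeomorphisms into a coordinate of the disc gives homomorphisms
\[\lambda\colon\pi_k\Diff(D^d,\del)\to\pi_{k-1}\Diff(D^{d+1},\del),\]
whose iterates we also call $\lambda$. In the notation of \cite{CSS}, the Gromoll
filtration consists of the subgroups
\[\Gamma^n_{(d)}=\mathrm{Im}\bigl(\lambda\colon\pi_{n-d-1}\Diff(D^d,\del)\to\Gamma^n\bigr),
\qquad d\le n-1.\]
The \emph{disc of origin} of a homotopy sphere is the least $d$ for which it lies
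in $\Gamma^n_{(d)}$.

The $\alpha$-invariant $\alpha\colon\Theta_n\to KO_n$ is the real index of the
Dirac operator. We use the same letter for its composite with $\lambda$. As
$\Theta_n$ is finite, $\alpha$ can be non-zero only if $n\equiv1,2\pmod 8$, and
then $KO_n=\Z/2$. In these dimensions Hitchin \cite{H} used that $\alpha$ is
non-zero on $\Gamma^n_{(n-2)}$. Crowley and Schick \cite{CS} reached the
$7$-disc for $n\equiv2\pmod 8$. Crowley, Schick and Steimle
\cite[Theorem 1.1]{CSS} proved that
$\alpha\colon\pi_{n-7}\Diff(D^6,\del)\to KO_n$ is split surjective in both
congruence classes; to our knowledge this is the strongest earlier result. Our
main theorem takes one more step and shows that it is the last one.

\begin{theorem}\label{thm:main}
Let $n=8j+\epsilon$ with $j\ge1$ and $\epsilon\in\{1,2\}$, and let $d\le n-1$.
Then
\[\alpha\colon\pi_{n-d-1}\Diff(D^d,\del)\to KO_n\]
is surjective if and only if $d\ge5$. More precisely:
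\begin{enumerate}
\item[(a)] There is $x\in\pi_{n-6}\Diff(D^5,\del)$ with $\alpha(x)\neq0$ and
$4x=0$, such that $\lambda(x)\in\pi_{n-7}\Diff(D^6,\del)$ has order two. If
$\epsilon=2$, then $x$ itself has order two.
\item[(b)] The $\alpha$-invariant vanishes on $\pi_{n-5}\Diff(D^4,\del)$.
\end{enumerate}
Hence there is a homotopy $n$-sphere of order two with non-trivial
$\alpha$-invariant and disc of origin exactly $5$, and no homotopy sphere with
non-trivial $\alpha$-invariant has a smaller disc of origin.
\end{theorem}

Part (a) contains \cite[Theorem 1.1]{CSS}. It also shows that
$\alpha\colon\Gamma^n_{(5)}\to KO_n$ splits for both values of $\epsilon$. One
point is left undecided: for $\epsilon=1$ we do not know whether $\alpha$ already
splits on the group $\pi_{n-6}\Diff(D^5,\del)$; see Remark~\ref{rem:split}.

The difference between the dimensions four and five is visible already in
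$\Theta_7\cong\Z/28$.

\begin{theorem}\label{thm:seven}
The element of order two in $\Theta_7$ is the image of an element of order two in
$\pi_1\Diff(D^5,\del)$. It is not the image of an element of order two in
$\pi_2\Diff(D^4,\del)$.
\end{theorem}

Cerf's theorem \cite{Cerf} provides some lift to $\pi_1\Diff(D^5,\del)$, so the
content of the first statement is the order of the lift.
Appendix~\ref{sec:table} lists the resulting information on the Gromoll filtration.

\subsection{Harmonic spinors and diffeomorphism groups}

B\"ar and Dahl \cite[Conjecture A]{BD} conjectured that every closed spin
manifold of dimension $m\ge3$ carries a metric whose Dirac operator has non-zero
kernel. This was proved by Hitchin \cite{H} for $m\equiv0,\pm1\pmod 8$, by B\"ar
\cite{Baer} for $m\equiv3\pmod4$, and in \cite{CSS} for all $m\ge6$. In dimension
five Dahl \cite{Dahl} proved it for $S^5$ and certain other manifolds. The
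account of Lockman \cite{Lockman} lists $m=4$ and $m=5$ as the open cases.

Let $M$ be a closed connected spin $m$-manifold, and let $\Inv(M)$ be its space
of metrics with invertible Dirac operator. An embedded disc $D^m\subset M$ and a
metric $g_0\in\Inv(M)$ give, for $k\ge1$, homomorphisms
\begin{equation}\label{eq:Hitchin}
\pi_k\Diff(D^m,\del)\to\pi_k\Diff(M)\to\pi_k(\Inv(M),g_0)
\xrightarrow{\ \inddiff\ }KO_{m+k+1}.
\end{equation}
The first extends diffeomorphisms by the identity, the second pulls back $g_0$,
and the third is the index difference. By a theorem of Hitchin the composite is
$\alpha$; see \cite[Section 4]{H} and \cite[Section 1.1]{CSS}.

\begin{theorem}\label{thm:harmonic}
Every closed connected spin $5$-manifold $M$ has a metric with a non-zero
harmonic spinor. For $k\equiv3,4\pmod8$ and every $g_0\in\Inv(M)$, the maps
\[\pi_k\Diff(M)\to KO_{k+6}\qquad\text{and}\qquad\pi_k(\Inv(M),g_0)\to KO_{k+6}\]
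of \eqref{eq:Hitchin} are onto. They are split for $k\equiv4\pmod 8$.
\end{theorem}

\begin{proof}
For the statements on homotopy groups, insert the class $x$ of
Theorem~\ref{thm:main}(a), with $n=k+6$, into \eqref{eq:Hitchin}. They imply that
$\Inv(M)$ is empty or not contractible. The space of all metrics is convex and
non-empty, so it differs from $\Inv(M)$.
\end{proof}

\begin{remark}
Since $KO_5=0$, the space $\Inv(M)$ is never empty in dimension five \cite{ADH}.
Thus $\pi_k\Diff(M)\ne0$ for all such $M$ and $k$. For $m=4$,
Theorem~\ref{thm:main}(b) says that the composite \eqref{eq:Hitchin} is zero.
The remaining case of the conjecture therefore cannot be settled by this method.
\end{remark}

\subsection{Positive curvature}

Let $\Pos(M)$ be any diffeomorphism invariant space of metrics of positive scalar
curvature, for example that of the metrics of positive Ricci curvature or of
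positive sectional curvature. The Schr\"odinger--Lichnerowicz formula gives
$\Pos(M)\subset\Inv(M)$. For $g_0\in\Pos(M)$ the middle map of
\eqref{eq:Hitchin} factors through $\pi_k(\Pos(M),g_0)$, and we obtain:

\begin{corollary}
Let $M$ be a closed connected spin $5$-manifold and $g_0\in\Pos(M)$. Then
$\inddiff\colon\pi_k(\Pos(M),g_0)\to KO_{k+6}=\Z/2$ is onto for
$k\equiv3,4\pmod8$, and split for $k\equiv4\pmod 8$. In particular, every
component of the space of metrics of positive sectional curvature on $S^5$ has
infinitely many non-trivial homotopy groups.
\end{corollary}

The counterpart in dimensions at least six is in \cite{CSS}. For the space of all
metrics of positive scalar curvature, the index difference was shown to be
non-trivial by Botvinnik, Ebert and Randal-Williams \cite{BERW}, and Perlmutter
\cite{Perl} extended their work to dimension five. Those arguments use surgery
and do not apply to the stronger curvature conditions.

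\subsection{The Kirby--Siebenmann class and Toda brackets}

Morlet's theorem identifies $\pi_{n-d-1}\Diff(D^d,\del)$ with $\pi_n(PL_d/O_d)$.
The classes of \cite{CSS} are Toda brackets formed on the element of order two in
$\pi_7(PL_6/O_6)\cong\Z/28$. This group is in the stable range, whereas
$\pi_7(PL_5/O_5)$ is not, and we do not compute it. Instead we use the fibration
\begin{equation}\label{eq:fibration}
PL_5/O_5\to TOP_5/O_5\to TOP_5/PL_5\simeq K(\Z/2,3).
\end{equation}
The $\alpha$-invariant is induced by a stable vector bundle on the total space.
By multiplying two maps from a Moore space into $TOP_5$, we show that the eighth
Stiefel--Whitney class of this bundle does not come from the base. It is
therefore non-zero on the fibre, and the fibre is connected enough for this to
produce $2$-torsion in $\pi_7$. The Toda brackets of \cite{CSS} then give:

\begin{theorem}\label{thm:PL5O5}
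\begin{enumerate}
\item[(a)] There is an element $a\in\pi_7(PL_5/O_5)$ of order two whose image in
$\pi_7(PL/O)$ is non-zero.
\item[(b)] For $j\ge1$ there is $g\in\pi_{8j+1}(PL_5/O_5)$ with $\alpha(g)\neq0$
and $4g=0$, whose image in $\pi_{8j+1}(PL_6/O_6)$ has order two. The class
$g\circ\eta$ has order two, and $\alpha(g\circ\eta)\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $x$ correspond under Morlet's isomorphism to $g$ if $\epsilon=1$, and to
$g\circ\eta$ if $\epsilon=2$. Under this isomorphism $\lambda$ is stabilisation,
see (S1) below, so $x$ has the required properties. Its images under $\lambda$
show that $\alpha$ is onto for all $d\ge5$.
\end{proof}

\subsection{Families of four-spheres}

Theorem~\ref{thm:main}(b), and with it the vanishing of $\alpha$ for all $d\le4$,
comes from Seiberg--Witten theory.

\begin{theorem}\label{thm:index}
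Let $E\to B$ be a smooth fibre bundle over a compact connected manifold, whose
fibre is a closed connected $4$-manifold with $b_1=b_2=0$. Suppose that the
vertical tangent bundle has a spin structure. Then the index of the family of
Dirac operators is zero in $KO^{-4}(B)=KSp(B)$.
\end{theorem}

Baraglia \cite[Section 4]{Ba} proved that the image of this index in complex
$K$-theory vanishes, and we follow his comparison of Euler classes. His result
does not see the $\alpha$-invariant: for $k\equiv5,6\pmod8$ the group
$\widetilde{KSp}(S^k)=\Z/2$ maps to zero in $K(S^k)$. We work in real $K$-theory,
and pass from $\Pin(2)$ to $Sp(1)$ with the transfer of Becker and Gottlieb
\cite{BG}. Kang, Park and Taniguchi \cite{KPT} have recently used the same
monopole map to detect an exotic diffeomorphism of $S^4$.

\subsection{The groups $\pi_*(PL_d)$}

The maps $PL_d\to TOP_d\to G/O$ define an $\alpha$-invariant on the homotopy
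groups of $PL_d$ and $TOP_d$; see Section~\ref{sec:alpha}. It was shown in
\cite{CSS} to be split onto for $d\ge6$.

\begin{theorem}\label{thm:PL}
Let $n\ge9$ and $n\equiv1,2\pmod8$. Then $\alpha\colon\pi_n(PL_d)\to KO_n$ is onto
if and only if $d\ge5$. In particular, $\alpha\colon\pi_n(TOP_5)\to KO_n$ is onto.
\end{theorem}

Section~\ref{sec:prelim} collects the facts we need about smoothing theory, Moore
spaces and the $\alpha$-invariant. Section~\ref{sec:five} treats the $5$-disc and
proves Theorem~\ref{thm:PL5O5}. Section~\ref{sec:four} treats the $4$-disc,
proves Theorems~\ref{thm:index} and~\ref{thm:main}(b), and completes the proofs
of Theorems~\ref{thm:seven} and~\ref{thm:PL}.

\section{Smoothing theory, $\pi_*^M(X)$ and the $\alpha$-invariant}\label{sec:prelim}

Homology and cohomology have coefficients in $\Z/2$ unless others are shown. In
Sections~\ref{sec:prelim} and~\ref{sec:five} all maps are based.

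\subsection{Smoothing theory}

We write $PL_d$ and $TOP_d$ for the groups of piecewise linear and of topological
homeomorphisms of $\R^d$ fixing the origin, and $G$ for the monoid of stable
self-equivalences of spheres. The prefix $S$ denotes the identity component. We
use the following results.
\begin{enumerate}
\item[(S1)] For $n\ge7$ and $d<n$ there are isomorphisms
$\pi_{n-d-1}\Diff(D^d,\del)\cong\pi_n(PL_d/O_d)$. They carry $\lambda$ to the
stabilisation maps, compatibly with the isomorphism $\Theta_n\cong\pi_n(PL/O)$.
This is Morlet's theorem; see \cite[Theorems 1.3 and 4.4]{BL},
\cite[Section 2]{CS} and \cite[Section 1.3]{CSS}.
\item[(S2)] For $d\ge5$ the map $TOP_d/PL_d\to TOP/PL\simeq K(\Z/2,3)$ is a weak
equivalence, and $TOP_d/O_d\to TOP/O$ is $(d+2)$-connected
\cite[Essay V, \S5]{KS}.
\item[(S3)] The space $PL/O$ is $6$-connected with finite homotopy groups, and
$\pi_7(PL/O)\cong\Z/28$. Moreover $\pi_3(G/O)=0$, and $\pi_4(G/O)$ and
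$\pi_4(G/TOP)$ are infinite cyclic \cite{KM,KS,MM}.
\end{enumerate}
By (S2) and the five lemma, $PL_d/O_d\to PL/O$ is $(d+2)$-connected for $d\ge5$.
Consequently
\begin{equation}\label{eq:connectivity}
PL_5/O_5\text{ is $6$-connected},\qquad
\pi_7(PL_6/O_6)\xrightarrow{\ \cong\ }\pi_7(PL/O).
\end{equation}

\subsection{Mod $2$ homotopy groups}

For $k\ge3$ let $M_k=S^k\cup_2e^{k+1}$, with inclusion $i\colon S^k\to M_k$ and
collapse map $c\colon M_k\to S^{k+1}$. The abelian group $\pi_k^M(X)=[M_k,X]$
lies in a natural exact sequence
\begin{equation}\label{eq:Moore}
0\to\pi_{k+1}(X)/2\xrightarrow{\,c^*\,}\pi_k^M(X)\xrightarrow{\,i^*\,}{}_2\pi_k(X)\to0,
\end{equation}
where ${}_2A=\{y\in A\mid 2y=0\}$. If $\bar x\in\pi_k^M(X)$ restricts to
$x\in\pi_k(X)$, then
\begin{equation}\label{eq:twice}
2\bar x=x\circ\eta\circ c.
\end{equation}
For both facts see \cite{N} or \cite[Section 2.2]{CSS}. Let $[M_k]$ be the
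generator of $H_{k+1}(M_k)$. We need the following form of the Hurewicz theorem.

\begin{lemma}\label{lem:Hurewicz}
If $X$ is $(k-1)$-connected, then every element of $H_{k+1}(X)$ has the form
$\bar x_*[M_k]$ with $\bar x\in\pi_k^M(X)$.
\end{lemma}

\begin{proof}
The homomorphism $\bar x\mapsto\bar x_*[M_k]$ and the integral Hurewicz maps take
\eqref{eq:Moore} to the universal coefficient sequence
\[0\to H_{k+1}(X;\Z)/2\to H_{k+1}(X)\to{}_2H_k(X;\Z)\to0.\]
The integral Hurewicz map is bijective in degree $k$ and onto in degree $k+1$.
Hence the middle map is onto.
\end{proof}

\subsection{The $\alpha$-invariant}\label{sec:alpha}

A spin vector bundle with a fibre homotopy trivialisation has two
$KO$-orientations. Their ratio defines a map from $G/O$ to the component of $1$
in the zeroth space of $KO$. For $\phi\colon X\to G/O$ we write the resulting
class as
\[1+\xi(\phi),\qquad \xi(\phi)\in\wKO(X)=[X,BO].\]
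We use the same notation for maps into spaces which map to $G/O$, such as
$STOP_5$, $TOP_5/O_5$ and $PL/O$. The class $\xi$ is natural in $X$, and it is
additive in $\phi$ when $X$ is a suspension. On homotopy groups it is denoted by
$\alpha$. It has the following properties; see \cite[Section 2.3]{CSS}.
\begin{enumerate}
\item[(A1)] On $\pi_n(G/O)$ it gives the Dirac index of the source of the
corresponding normal map to $S^n$. In particular, on $\pi_n(PL/O)\cong\Theta_n$
it is the $\alpha$-invariant of Section~\ref{sec:intro}.
\item[(A2)] On the universal cover of $SG$, the class $1+\xi$ is induced by the
unit map from the sphere spectrum to $KO$. So if $X$ is a simply connected finite
complex and $\phi,\psi\colon X\to SG$ have pointwise product $\phi\psi$, then
\[1+\xi(\phi\psi)=(1+\xi(\phi))(1+\xi(\psi)).\]
\end{enumerate}

Let $\gamma_4\in\wKO(S^4)$ be the reduced class of the quaternionic Hopf bundle,
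and let $\gamma_8$ generate $\wKO(S^8)$. Then $\gamma_4$ is a generator,
$w_4(\gamma_4)\neq0$, and $\gamma_4\times\gamma_4=\pm4\gamma_8$. By
\eqref{eq:Moore},
\[\wKO(M_3)=\{0,c^*\gamma_4\}\cong\Z/2,\qquad\wKO(M_7)=\{0,c^*\gamma_8\}\cong\Z/2.\]
The generator of $\pi_4(G/O)$ corresponds to a spin manifold of signature
$\pm16$, hence of $\hat A$-genus $\mp2$. Its index generates $KO_4$, so (A1) gives
\begin{equation}\label{eq:pi4}
\alpha\colon\pi_4(G/O)\xrightarrow{\ \cong\ }KO_4.
\end{equation}

The next lemma is the Toda bracket construction of \cite[Section 3.1]{CSS},
stated without the assumption made there that $x$ is divisible by two.

\begin{lemma}\label{lem:Toda}
Let $X$ be a space with a map to $PL/O$. Suppose that $\bar x\in\pi_7^M(X)$ has
$\xi(\bar x)\ne0$, and put $x=\bar x\circ i$. Then for every $j\ge1$ there are
$g\in\pi_{8j+1}(X)$ and $\mu\in\pi_{8j+1}(S^8)$ such that
\[\alpha(g)\neq0,\qquad 2g=x\circ\eta\circ\mu,\qquad 4g=0.\]
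Moreover, $g\circ\eta$ has order two and $\alpha(g\circ\eta)\ne0$.
\end{lemma}

\begin{proof}
There is an element $f\in\pi_{8j-2}(S^5)$ of order two whose stable class has
non-zero image in $KO_{8j-7}$. For $j=1$ take $\eta$. For $j\ge2$ these are the
elements of Adams \cite[Theorem 1.2]{Adams}, desuspended in
\cite[Lemma 2.14]{CS}. Since $\Sigma f$ is a suspension of order at most two, its
composite with the degree two map of $S^6$ is null. Hence there is
$h\colon S^{8j}\to M_6$ with $c\circ h=\Sigma^2f$. Put
\[\mu=\Sigma^3f=c\circ\Sigma h,\qquad g=\bar x\circ\Sigma h.\]
As $\xi(\bar x)=c^*\gamma_8$, we have $\alpha(g)=\mu^*\gamma_8$. This is the product
of the Bott class with the image of $f$ in $KO_{8j-7}$, so it is non-zero.

Precomposition with the suspension $\Sigma h$ is additive. So \eqref{eq:twice}
gives $2g=x\circ\eta\circ\mu$, and $4g=0$ because $2\mu=0$. The last statement
holds since $2\eta=0$ and multiplication by $\eta$ is an isomorphism
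$KO_{8j+1}\to KO_{8j+2}$.
\end{proof}

\section{The $5$-disc and the Kirby--Siebenmann class}\label{sec:five}

We write the fibration \eqref{eq:fibration} as
\[F\longrightarrow Z\xrightarrow{\ p\ }K.\]
Let $\iota\in H^3(K)$ be the fundamental class, and let $w\in H^8(Z)$ be the
eighth Stiefel--Whitney class of $\xi(\mathrm{id}_Z)\colon Z\to BO$. By
\eqref{eq:connectivity}, $\pi_3(Z)=\Z/2$ and $\pi_4(Z)=0$.

\subsection{A Moore space in $TOP_5$}

Let $u\in H^3(M_3)$ and $v=\Sq^1u\in H^4(M_3)$ be the generators.

\begin{lemma}\label{lem:t}
There is a map $t\colon M_3\to STOP_5$ whose projection to $Z$ pulls $p^*\iota$
back to $u$, and for which $\xi(t)=c^*\gamma_4$.
\end{lemma}

\begin{proof}
As $\pi_4(Z)=0$ and $\pi_2(O_5)=0$, there is an exact sequence
\[0\to\pi_3(O_5)\to\pi_3(TOP_5)\to\pi_3(Z)\to0,\]
with outer terms $\Z$ and $\Z/2$. If it did not split, a generator of
$\pi_3(O_5)$ would be divisible by two in $\pi_3(TOP_5)$. This is impossible,
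because it maps to a generator of $\pi_3(SG)\cong\Z/24$. So some element of order
two in $\pi_3(TOP_5)$ is non-zero in $\pi_3(Z)$. Let $t$ be an extension of it
over $M_3$. This gives the first property.

Suppose that the composite $\phi\colon M_3\to TOP/O\to G/O$ defined by $t$ were
null. Then $M_3\to TOP/O$ would lift to the homotopy fibre $\Omega(G/TOP)$. The
restriction of the lift to $S^3$ would be a torsion element of
$\pi_4(G/TOP)\cong\Z$, hence zero. But $t\circ i$ is non-zero in
$\pi_3(Z)\cong\pi_3(TOP/O)$. Thus $\phi$ is a non-zero element of
$\pi_3^M(G/O)\cong\pi_4(G/O)/2$. By \eqref{eq:pi4}, $\xi$ maps this group
isomorphically onto $\wKO(M_3)$.
\end{proof}

\subsection{The $\alpha$-invariant on $\pi_*(PL_5/O_5)$}

\begin{proposition}\label{prop:w8}
The restriction of $w$ to $F$ is non-zero.
\end{proposition}

\begin{proof}
Use the group structure of $TOP_5$ to define
\[z\colon M_3\times M_3\to STOP_5\to Z,\qquad (y_1,y_2)\mapsto[\,t(y_1)\,t(y_2)\,].\]
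Let $u_r$, $v_r$ and $\xi_r$, for $r=1,2$, be the pull-backs of $u$, $v$ and
$c^*\gamma_4$ along the two projections.

We first compute $z^*w$. By (A2) and Lemma~\ref{lem:t},
$\xi(z)=\xi_1+\xi_2+\xi_1\xi_2$. The product $\xi_1\xi_2$ is the pull-back of
$\gamma_4\times\gamma_4=\pm4\gamma_8$ along a map which factors through
$M_3\wedge S^4=M_7$. It vanishes, since $\wKO(M_7)\cong\Z/2$. So the total
Stiefel--Whitney class of $\xi(z)$ is $(1+v_1)(1+v_2)$, and
\begin{equation}\label{eq:w8}
z^*w=v_1v_2\neq0.
\end{equation}

Next we show that $(pz)^*$ is zero on $H^8(K)$. The map $z$ restricts to the
projection of $t$ on each axis, so $(pz)^*\iota=u_1+u_2$. By Serre's computation
\cite{Serre}, the ring $H^*(K)$ is polynomial, and its generators of degree at
most $8$ are
\[\iota,\quad\Sq^1\iota,\quad\Sq^2\iota,\quad\Sq^2\Sq^1\iota,\quad\Sq^3\Sq^1\iota,\]
of degrees $3,4,5,6,7$. Hence $H^8(K)$ is spanned by $(\Sq^1\iota)^2$ and
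$\iota\cdot\Sq^2\iota$. As $M_3$ is $4$-dimensional,
\[(pz)^*(\Sq^1\iota)^2=v_1^2+v_2^2=0,\qquad
(pz)^*\Sq^2\iota=\Sq^2u_1+\Sq^2u_2=0.\]
Comparing with \eqref{eq:w8}, we conclude that $w\notin p^*H^8(K)$.

Finally, $F$ is $6$-connected and $K$ is $2$-connected. The only terms of total
degree $8$ in the Serre spectral sequence which can be non-zero are therefore
$E_2^{8,0}$ and $E_2^{0,8}$. So $H^8(K)\to H^8(Z)\to H^8(F)$ is exact, and
$w|_F\ne0$.
\end{proof}

\begin{corollary}\label{cor:abar}
There is $\bar a\in\pi_7^M(F)$ with $\xi(\bar a)\neq0$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:w8}, $w$ is non-zero on some class in $H_8(F)$. By
Lemma~\ref{lem:Hurewicz}, this class is $\bar a_*[M_7]$ for some $\bar a$. Then
$w_8(\xi(\bar a))=\bar a^*w\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PL5O5}]
Put $a=\bar a\circ i$, so that $2a=0$. The homomorphism
$\alpha\colon\pi_8(PL/O)\to KO_8\cong\Z$ is zero, because its source is finite.
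By \eqref{eq:Moore} it follows that
\begin{equation}\label{eq:bottom}
\xi\colon\pi_7^M(PL/O)\to\wKO(M_7)\quad\text{factors through }
i^*\colon\pi_7^M(PL/O)\to{}_2\pi_7(PL/O).
\end{equation}
Since $\xi(\bar a)\neq0$, the image of $a$ in $\pi_7(PL/O)$ is non-zero. This
proves (a).

For (b), apply Lemma~\ref{lem:Toda} to $\bar a$. Only the order of the image of
$g$ in $\pi_{8j+1}(PL_6/O_6)$ remains to be checked. By \eqref{eq:connectivity},
$a$ maps to the element of order two in $\pi_7(PL_6/O_6)\cong\Z/28$, which is
divisible by two. Hence $a\circ\eta$ maps to zero, and so does
$2g=a\circ\eta\circ\mu$. The image of $g$ is non-zero, as $\alpha(g)\neq0$.
\end{proof}

\begin{remark}\label{rem:split}
The class $g$ has order two in $\pi_{8j+1}(F)$ if $a\circ\eta=0$, for instance if
$a$ is divisible by two in $\pi_7(F)\cong\pi_1\Diff(D^5,\del)$. The argument above
does not decide whether this is so.
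\end{remark}

\subsection{The $\alpha$-invariant on $\pi_*(PL_5)$}

\begin{lemma}\label{lem:lift}
Every map $M_7\to F$ lifts to $PL_5$ up to homotopy.
\end{lemma}

\begin{proof}
We must show that the composite $\theta\colon M_7\to F\to BO_5$ is null. We use
the following classical values \cite{Mimura,Toda}: $\pi_6(SO_5)=0$,
$\pi_7(SO_5)\cong\Z$, the image of $\pi_7(SO_5)$ in $\pi_7(SO)$ has index $8$, and
$\pi_{12}(S^5)\cong\Z/30$. The stable $J$-homomorphism is onto
$\pi_7^s\cong\Z/240$, so it sends a generator of $\pi_7(SO_5)$ to an element of
order $30$. Hence $J\colon\pi_7(SO_5)\to\pi_{12}(S^5)$ is onto.

By \eqref{eq:Moore}, $\theta=y\circ c$ for some $y\in\pi_8(BO_5)=\pi_7(SO_5)$. As
$\theta$ becomes null in $BPL_5$, the same sequence shows that the image of $y$ in
$\pi_7(PL_5)$ is divisible by two. The action of $PL_5$ on $\R^5\cup\{\infty\}$
factors $J$ through $\pi_7(PL_5)$, so $J(y)$ is divisible by two in $\Z/30$.
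Therefore $y$ is divisible by two, and $\theta$ is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PL} for $d\ge5$]
Lift $\bar a$ to $PL_5$ and apply Lemma~\ref{lem:Toda}. The resulting classes
remain detected by $\alpha$ in $PL_d$ for $d\ge5$ and in $TOP_5$.
\end{proof}

\section{The $4$-disc and the monopole map}\label{sec:four}

\subsection{The monopole map of a spin family}

Let $\Pin(2)\subset Sp(1)$ be the normaliser of the circle $S^1$. It acts on
quaternionic vector bundles by scalar multiplication, and on real vector bundles
through $\Pin(2)/S^1=\{\pm1\}$. For a vector bundle $W$, let $S^W$ be its fibrewise
one-point compactification.

The only input from gauge theory is the finite dimensional approximation of the
monopole map. It is due to Bauer and Furuta \cite{BF}, and for families to Szymik
\cite{Sz} and Baraglia and Konno \cite{BK}. We use it in the form given in
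\cite[Section 2]{Ba}, specialised to $b^+=0$.

\begin{theorem}\label{thm:BF}
Let $E\to B$ be as in Theorem~\ref{thm:index}. There are quaternionic vector
bundles $V,V'$ and a real vector bundle $U$ over $B$, such that
$[V]-[V']\in KSp(B)$ is the index of the family of Dirac operators, and a
fibrewise pointed $\Pin(2)$-equivariant map
\[f\colon S^{V\oplus U}\to S^{V'\oplus U}\]
which restricts to the identity of $S^U$.
\end{theorem}

\subsection{Euler classes in real $K$-theory}

We identify $KO^4(X)$ with $KSp(X)$. For a quaternionic line bundle $L$ put
$e(L)=[L]-[\HH]\in KO^4(X)$. Three standard facts are needed.
\begin{enumerate}
\item[(K1)] Let $L,L'$ be quaternionic line bundles. Over the total space of the
real $4$-plane bundle $\Hom_\HH(L,L')$ there is a tautological map $L\to L'$,
invertible away from the zero section. Its difference class generates
$\widetilde{KSp}(S^4)$ on each fibre, so it is a Thom class for $KO$. With a
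suitable choice of sign, its Euler class is $[L]-[L']=e(L)-e(L')$.
\item[(K2)] Let $W$ be a quaternionic bundle of rank $k$ over a finite complex
$X$, with projective bundle $P(W)$ and tautological line bundle $L$. Then
$KO^*(P(W))$ is free over $KO^*(X)$ on $1,y,\dots,y^{k-1}$, where $y=e(L)$. If $W$
is trivial, then $y^k=0$. See \cite{CF}.
\item[(K3)] Let $\pi\colon X'\to X$ be a fibre bundle over a connected finite
complex, associated to a smooth action of a compact Lie group on a closed
manifold $Q$. There is a $KO^*(X)$-linear transfer
$\pi_!\colon KO^*(X')\to KO^*(X)$, and $\pi_!(1)$ has virtual rank $\chi(Q)$. See
\cite{BG}.
\end{enumerate}

\begin{proposition}\label{prop:rigid}
Let $V,V'$ be quaternionic bundles of the same rank, and $U$ a real bundle, over
a connected finite complex $B$. If there is a fibrewise pointed $\Pin(2)$-map
$f\colon S^{V\oplus U}\to S^{V'\oplus U}$ which is the identity on $S^U$, then
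$[V]=[V']$ in $KSp(B)$.
\end{proposition}

\begin{proof}
By (K2), pull-back to a quaternionic flag bundle is injective in $KO$-theory. So
we may assume that $V=V_1\oplus\dots\oplus V_r$ and
$V'=V'_1\oplus\dots\oplus V'_r$ are sums of quaternionic line bundles. After
smashing $f$ with an identity map we may also assume that $U=B\times\R^{4m}$.

Over the commutative ring $R=\bigoplus_kKO^{4k}(B)$ consider the monic polynomials
\[q(y)=\prod_{l=1}^r\bigl(y-e(V_l)\bigr),\qquad
q'(y)=\prod_{l=1}^r\bigl(y-e(V'_l)\bigr).\]
The classes $e(V_l)$ vanish on a point, so the ideal $I$ which they generate
satisfies $I^s=0$ for some $s$. Modulo $q$, the element $y^r$ is a polynomial with
coefficients in $I$. Hence $y^{rs}$ lies in the ideal $(q)\subset R[y]$. Fix
$N\ge rs$. Let $L$ be the tautological bundle of $\HH P^N$, and identify $y$ with
$e(L)$. By (K2),
\[\bigoplus_kKO^{4k}(B\times\HH P^N)=R[y]/(y^{N+1}).\]

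Put $Y=S(\HH^{N+1})/\Pin(2)$. The projection
\[\pi\colon B\times Y\to B\times\HH P^N\]
is a bundle with fibre $Sp(1)/\Pin(2)=\R P^2$. Multiplying by $S(\HH^{N+1})$ and
dividing by $\Pin(2)$ turns $V$, $V'$ and $U$ into the following bundles over
$B\times Y$:
\[\mathcal V=\pi^*\Hom_\HH(L,V),\qquad\mathcal V'=\pi^*\Hom_\HH(L,V'),\qquad
\mathcal U=\ell^{\oplus4m}.\]
Here $\ell$ is the real line bundle of the character $\Pin(2)\to\{\pm1\}$. Since
$\ell^{\oplus4}\cong\Hom_\HH(\HH,\ell\otimes\HH)$, all three are sums of bundles
of the kind in (K1). Taking products gives Thom classes $\tau_{\mathcal V}$,
$\tau_{\mathcal V'}$ and $\tau_{\mathcal U}$. The Euler classes of the first two
are $\pi^*q(y)$ and $\pi^*q'(y)$.

The map $f$ induces a map $\hat f$ from the Thom space of
$\mathcal V\oplus\mathcal U$ to that of $\mathcal V'\oplus\mathcal U$, which is
the identity on the Thom space of $\mathcal U$. By the Thom isomorphism,
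\[\hat f^*(\tau_{\mathcal V'}\tau_{\mathcal U})=\beta\cdot\tau_{\mathcal V}\tau_{\mathcal U}
\qquad\text{for some }\beta\in KO^0(B\times Y).\]
Restricting to the Thom space of $\mathcal U$ and cancelling $\tau_{\mathcal U}$,
we get $\pi^*q'(y)=\beta\cdot\pi^*q(y)$. Applying the transfer gives
\[\pi_!(1)\cdot q'(y)=\pi_!(\beta)\cdot q(y)\quad\text{in }R[y]/(y^{N+1}).\]
As $\chi(\R P^2)=1$, the class $\pi_!(1)$ is the sum of $1$ and a nilpotent
element, so it is a unit. Therefore $q'$ lies in the ideal $(q,y^{N+1})=(q)$ of
$R[y]$. Both polynomials are monic of degree $r$, so $q'=q$. The coefficients of
$y^{r-1}$ give $\sum_le(V_l)=\sum_le(V'_l)$, that is, $[V]=[V']$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
The fibre has signature zero, so its Dirac operator has index zero. Hence the
bundles $V$ and $V'$ of Theorem~\ref{thm:BF} have the same rank, and
Proposition~\ref{prop:rigid} applies.
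\end{proof}

\subsection{The $\alpha$-invariant on $\pi_*\Diff(D^4,\del)$}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $x\in\pi_{n-5}\Diff(D^4,\del)$, and let $\Sigma\in\Theta_n$ correspond to
$\lambda(x)$. Represent $x$ by a smooth family and extend it by the identity to
$S^4$. Clutching gives a smooth $S^4$-bundle $\rho\colon E\to S^{n-4}$. The
clutching diffeomorphism of $S^{n-5}\times S^4$ is supported in a disc
$D^{n-5}\times D^4$, on which it represents $\lambda(x)$. Hence, up to the
orientation of $\Sigma$,
\[E\cong(S^{n-4}\times S^4)\,\#\,\Sigma.\]
In particular $\alpha(E)=\alpha(\Sigma)$, because $S^{n-4}\times S^4$ is a spin
boundary.

The manifold $E$ is $3$-connected, so its tangent bundle and its vertical tangent
bundle have unique spin structures. By the index theorem for real families
\cite{AS}, the index of the fibrewise Dirac operators is the push-forward of $1$
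along $\rho$, an element of $KO^{-4}(S^{n-4})$. Pushing this element further to a
point gives $\alpha(E)$. The index is zero by Theorem~\ref{thm:index}, so
$\alpha(x)=\alpha(\Sigma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PL} for $d\le4$]
The $\alpha$-invariant on $\pi_n(PL_d)$ factors through $\pi_n(PL_4/O_4)$. There
it vanishes, by (S1) and Theorem~\ref{thm:main}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seven}]
The first statement follows from Theorem~\ref{thm:PL5O5}(a) and (S1). Suppose
that $b\in\pi_7(PL_4/O_4)$ has order two and the same image in $\pi_7(PL/O)$ as
$a$. Extend it to $\bar b\in\pi_7^M(PL_4/O_4)$. By \eqref{eq:bottom},
$\xi(\bar b)=\xi(\bar a)\ne0$. Lemma~\ref{lem:Toda} then gives a class with
non-trivial $\alpha$-invariant in $\pi_9(PL_4/O_4)\cong\pi_4\Diff(D^4,\del)$. This
contradicts Theorem~\ref{thm:main}(b).
\end{proof}

\appendix
\section{The Gromoll filtration: new values}\label{sec:table}

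The table shows the rows of \cite[Appendix A]{CSS} which are affected by our
results. The last column follows from Theorems~\ref{thm:main} and~\ref{thm:seven}.

\medskip\noindent
\begin{tabular}{|p{2.6cm}|p{3.3cm}|p{4.9cm}|}
\hline
Group & Known before & New\\ \hline
$\Gamma^7\cong\Z/28$ &
$\Gamma^7_{(5)}=\Gamma^7$ \cite{Cerf},\newline $\Gamma^7_{(4)}\neq\Gamma^7$ \cite{W} &
The element of order two has a lift of order two to $D^5$, and none of order two
to $D^4$.\\ \hline
$\Gamma^{10}\cong\Z/6$ &
$\Gamma^{10}_{(6)}\supset\Z/2$ \cite{CSS} &
$\Gamma^{10}_{(5)}\supset\Z/2$ and $\Gamma^{10}_{(4)}\subset\Z/3$.\\ \hline
$\Gamma^n$, $n\ge9$,\newline $n\equiv1,2 \bmod 8$ &
$\alpha$ is split onto on $\Gamma^n_{(6)}$ \cite{CSS} &
$\alpha$ is split onto on $\Gamma^n_{(5)}$ and zero on $\Gamma^n_{(4)}$. In
particular $\Gamma^n_{(4)}\neq\Gamma^n_{(5)}$.\\ \hline
\end{tabular}

\begin{thebibliography}{99}

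\bibitem{Adams} J.~F.~Adams, \emph{On the groups $J(X)$. IV}, Topology
\textbf{5} (1966), 21--71.

\bibitem{ADH} B.~Ammann, M.~Dahl and E.~Humbert, \emph{Surgery and harmonic
spinors}, Adv. Math. \textbf{220} (2009), 523--539.

\bibitem{AS} M.~F.~Atiyah and I.~M.~Singer, \emph{The index of elliptic
operators. V}, Ann. of Math. \textbf{93} (1971), 139--149.

\bibitem{Baer} C.~B\"ar, \emph{Metrics with harmonic spinors}, Geom. Funct.
Anal. \textbf{6} (1996), 899--942.

\bibitem{BD} C.~B\"ar and M.~Dahl, \emph{Surgery and the spectrum of the Dirac
operator}, J. Reine Angew. Math. \textbf{552} (2002), 53--76.

\bibitem{Ba} D.~Baraglia, \emph{Constraints on families of smooth $4$-manifolds
from Bauer--Furuta invariants}, Algebr. Geom. Topol. \textbf{21} (2021),
317--349; arXiv:1907.03949.

\bibitem{BK} D.~Baraglia and H.~Konno, \emph{On the Bauer--Furuta and
Seiberg--Witten invariants of families of $4$-manifolds}, J. Topol. \textbf{15}
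(2022), 505--586.

\bibitem{BF} S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of
Seiberg--Witten invariants. I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem{BG} J.~C.~Becker and D.~H.~Gottlieb, \emph{The transfer map and fiber
bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem{BERW} B.~Botvinnik, J.~Ebert and O.~Randal-Williams, \emph{Infinite loop
spaces and positive scalar curvature}, Invent. Math. \textbf{209} (2017),
749--835.

\bibitem{BL} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of
diffeomorphisms. I, II}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--50.

\bibitem{Cerf} J.~Cerf, \emph{La stratification naturelle des espaces de
fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie},
Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

\bibitem{CF} P.~E.~Conner and E.~E.~Floyd, \emph{The relation of cobordism to
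$K$-theories}, Lecture Notes in Math. 28, Springer, 1966.

\bibitem{CS} D.~Crowley and T.~Schick, \emph{The Gromoll filtration,
$KO$-characteristic classes and metrics of positive scalar curvature}, Geom.
Topol. \textbf{17} (2013), 1773--1789.

\bibitem{CSS} D.~Crowley, T.~Schick and W.~Steimle, \emph{Harmonic spinors and
metrics of positive curvature via the Gromoll filtration and Toda brackets},
J. Topol. \textbf{11} (2018), 1077--1099; arXiv:1612.04660.

\bibitem{Dahl} M.~Dahl, \emph{On the space of metrics with invertible Dirac
operator}, Comment. Math. Helv. \textbf{83} (2008), 451--469.

\bibitem{G} D.~Gromoll, \emph{Differenzierbare Strukturen und Metriken positiver
Kr\"ummung auf Sph\"aren}, Math. Ann. \textbf{164} (1966), 353--371.

\bibitem{H} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974),
1--55.

\bibitem{KPT} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic diffeomorphisms and
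psc metrics on the $4$-sphere}, arXiv:2611.37808.

\bibitem{KM} M.~A.~Kervaire and J.~W.~Milnor, \emph{Groups of homotopy spheres.
I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem{KS} R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on
topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88,
Princeton Univ. Press, 1977.

\bibitem{Lockman} S.~Lockman, \emph{A non-trivial index difference on surfaces of
genus at least $3$}, arXiv:2606.12283.

\bibitem{MM} I.~Madsen and R.~J.~Milgram, \emph{The classifying spaces for
surgery and cobordism of manifolds}, Ann. of Math. Stud. 92, Princeton Univ.
Press, 1979.

\bibitem{Mimura} M.~Mimura, \emph{The homotopy groups of Lie groups of low rank},
J. Math. Kyoto Univ. \textbf{6} (1967), 131--176.

\bibitem{N} J.~A.~Neisendorfer, \emph{Homotopy groups with coefficients},
J. Fixed Point Theory Appl. \textbf{8} (2010), 247--338.

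\bibitem{Perl} N.~Perlmutter, \emph{Parametrized Morse theory and positive scalar
curvature}, preprint, 2017.

\bibitem{Serre} J.-P.~Serre, \emph{Cohomologie modulo $2$ des complexes
d'Eilenberg--MacLane}, Comment. Math. Helv. \textbf{27} (1953), 198--232.

\bibitem{Sz} M.~Szymik, \emph{Characteristic cohomotopy classes for families of
$4$-manifolds}, Forum Math. \textbf{22} (2010), 509--523.

\bibitem{Toda} H.~Toda, \emph{Composition methods in homotopy groups of spheres},
Ann. of Math. Stud. 49, Princeton Univ. Press, 1962.

\bibitem{W} M.~Weiss, \emph{Pinching and concordance theory}, J. Differential
Geom. \textbf{38} (1993), 387--416.

\end{thebibliography}
\end{document}
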